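# Iterated exponential bounds in the inverse theorem for the Gowers norms on all finite abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative form of the Jamneshan–Tao conjecture. A 1-bounded function on any finite abelian group with $U^{k+1}$ norm at least $\delta$ correlates with a degree-$k$ nilsequence on the group itself. The complexity of the nilsequence is at most an iterated exponential in $1/\delta$ whose height depends only on $k$. We also obtain such bounds in the Tao–Ziegler inverse theorem over $\mathbb F_2$, for every $k$. The proof is finitary and assumes no earlier inverse theorem.

## 1. Introduction

Throughout, $Z$ is a finite abelian group, $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$, and $\exp_h$ is the $h$-fold iterate of $\exp$.

Let $L$ be the group of real upper triangular block matrices with $(k+1)\times(k+1)$ blocks of size $D\times D$ and identity blocks on the diagonal. Let $L_j$ consist of those whose first $j-1$ block superdiagonals vanish, and let $\Gamma$ be the subgroup of integer matrices. Then $\mathcal N_{k,D}=L/\Gamma$ is a connected filtered nilmanifold of degree $k$. We give it the quotient of the right-invariant Riemannian metric that is Hilbert–Schmidt at the identity. A map $Z\to\mathcal N_{k,D}$ is *polynomial* if it sends cubes to Host–Kra cubes.

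**Theorem 1.** For each $k\ge1$ there are effective constants $h=O(3^k)$ and $b=b(k)$ with the following property. Let $0<\delta\le 1/2$, and let $f:Z\to\mathbb C$ be 1-bounded with $\|f\|_{U^{k+1}}\ge\delta$. Then there are a polynomial map $g:Z\to\mathcal N_{k,D}$ and a 1-bounded function $H$ on $\mathcal N_{k,D}$ such that
$$\big|\mathbb E_x f(x)\overline{H(g(x))}\big|\ge\tfrac12\delta^{2^{k+1}},\qquad D,\ \operatorname{Lip}(H)\le\exp_h(\delta^{-b}).$$

**Theorem 2.** With constants of the same form, if $Z=\mathbb F_2^m$ and $f$ is as above, there is a non-classical polynomial $P:Z\to\mathbb T$ of degree at most $k$ with $|\mathbb E_xf(x)e(-P(x))|\ge1/\exp_h(\delta^{-b})$.

### Previous results and what is new

Jamneshan and Tao [JT] conjectured that nilsequences suffice in the inverse theorem for all finite abelian groups. Candela, González-Sánchez and Szegedy proved a version with *projected* nilsequences, which live on a larger group [CGS1]. The bounded-exponent case was settled in [JST] and the bounded-rank case in [CGS2]. The full conjecture, also for compact groups, was proved in [CGS3]. These results give no bound on the complexity. In particular, [CGS1] and [CGS3] rest on the infinitary inverse theorem of [CS].

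Bounds were known in these cases:

- $U^3$ on all finite abelian groups [GT1, JT].
- $U^4$ on groups of order coprime to 6 (with almost-cubic phases on Bohr sets), and on $(\mathbb Z/2^d)^m$ [M1].
- All orders on intervals or cyclic groups of prime order [Man, LSS].
- All orders on $\mathbb F_p^m$ with $p\ge k+1$ [GM, M2].
- In low characteristic, $U^4$ [Tid], and $U^5,U^6$ over $\mathbb F_2$ [M3].

In several of these cases the known bounds are quasipolynomial or better, and we do not improve them. To my knowledge, Theorem 1 gives the first bounds on general finite abelian groups for $U^5$ and all higher norms. Theorem 2 gives the first bounds over $\mathbb F_2$ for $U^7$ and all higher norms.

### Method and credits

A spectral argument finds a function that correlates with $f$ and whose derivatives have lower order (§3). It is a finitary counterpart of the commutator argument of Host and Kra [HK] and of Szegedy's rank-one modules [Sz].

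This function yields an approximate cocycle, which we correct and integrate (§5). Here we use the tricubes of [ACS]. Our presentations and integration lemma are explicit counterparts of the free nilspaces and splitting theorem of [CGS4].

The bounded height comes from §4. Instead of making a map equidistributed, we construct a model that passes a list of tests fixed in advance. This needs only two recursive calls per degree. It uses the Bogdanov–Viola sampling idea [BV].

Finally we embed into a nilmanifold. That strategy is from [CGS3], but our construction is different.

### Conventions

In each statement, $M\ge2$ bounds the data: complexities, norms, numbers of objects and reciprocals of accuracies. A quantity has *height* $a$ if it is at most $\exp_a(M^b)$ with $b$ depending only on $k$. It is *controlled* if its height is an absolute constant. Heights add under composition. Implied constants may depend on $k$, except in heights. Nothing depends on $Z$.

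We write $\mathcal C$ for conjugation, $\|t\|$ for distance to $0$ in $\mathbb T$, and $z=|z|e(\arg z)$. For $c=(c_\omega)_{\omega\in\{0,1\}^n}$ put
$$\partial\theta(c)=\sum_\omega(-1)^{|\omega|}\theta(c_\omega),\qquad \Delta u(c)=\prod_\omega\mathcal C^{|\omega|}u(c_\omega).$$
Cubes in $Z$ are the maps $c_\omega=x+\omega\cdot h$, and $\|f\|_{U^n}^{2^n}=\mathbb E_c\Delta f(c)$. The vertex $c_0$ is the *root*.

Besides the Gowers–Cauchy–Schwarz inequality, we use two classical quantitative facts.

- Smith normal form can be reached by unimodular matrices with controlled entries [KB].
- Whitney's theorem [W]: a continuous function on a compact interval whose $n$th differences are bounded by $B$ is within $C_nB$ of a polynomial of degree less than $n$.

## 2. Presentations

A *presentation* $X=(F,\Phi)$ of step $\le j$ has weights $w_1,\dots,w_d\in\{1,\dots,j\}$ and a group $F=\prod F_i$. Each $F_i$ is $m_i^{-1}\mathbb Z$ for a positive integer $m_i$, or is $\mathbb R$ (then put $m_i=1$). The map $\Phi:\mathbb R^d\times\mathbb R^d\to\mathbb R^d$ has the form
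$$\Phi_i(x,\nu)=x_i+\nu_i+\Psi_i(x,\nu).\tag{1}$$
Here $x_l,\nu_l$ have weight $w_l$. The real polynomial $\Psi_i$ has weighted degree at most $w_i$, involves only variables of weight less than $w_i$, and satisfies $\Psi_i(x,0)=0$. We require that the *classes* $\Phi(x,\mathbb Z^d)$, $x\in F$, partition $F$. We write $\sim$ for the resulting equivalence. The *complexity* is a bound for $d$, the $m_i$ and the coefficients.

A polynomial map is *weighted* if each coordinate has weighted degree at most its own weight. Solving (1) in increasing weight gives a weighted map $N$, with controlled coefficients, such that $\Phi(x,N(x,y))=y$.

A *function on $X$* is a function on $F$ that is constant on classes. Its *norm* is its supremum plus its Lipschitz constant on $F\cap[-2,2]^d$. Applying the maps $\Phi(\cdot,\nu)$ shows that its Lipschitz constant on any ball of controlled radius is controlled.

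Every translate of the unit box $F\cap[0,1)^d$ meets each class exactly once, and the maps $\Phi(\cdot,\nu)$ preserve Haar measure. So a bounded Borel function on $X$ has the same average, denoted $\mathbf E$, on all Borel fundamental domains. Convolving with the unit box shows that $\mathbf E$ is also the limiting average for any asymptotically translation-invariant sequence of probability measures.

Coordinates of weight $j$ are *top* coordinates. Deleting them gives a presentation $X_<$. The *top group* $A$ is $F_{\rm top}$ modulo integer vectors, and it acts on classes. A function has *frequency* $\chi\in\widehat A$ if $u(x+a)=e(\chi\cdot a)u(x)$. We represent frequencies by integer vectors.

### Grids

A *grid* on a finite set $\Omega=\Omega_1\times\dots\times\Omega_n$ is a map $q:\Omega\to F$ such that $q_i$ is a sum of $F_i$-valued functions, each depending on at most $w_i$ arguments. Given a base point $o$, each $a\in\Omega$ indexes a monomial $v\mapsto\prod_{l:a_l\ne o_l}1[v_l=a_l]$. The condition says that $q_i$ is an $F_i$-combination of monomials with at most $w_i$ factors.

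Weighted maps preserve grids. Thus grids form a presentation, with the coefficients of $q_i$ as coordinates of weight $w_i$ and with $\Phi$ acting pointwise. Its equivalence is pointwise equivalence, because $N(q,q')$ is a real grid. Grids on $\{0,1\}^n$ are *cubes*, and their presentation is $C^n(X)$.

We use the following observation twice:

$(*)$ An iterated difference of $\theta$, with steps $y_l$ along coordinate axes of total weight $W$, equals $\pm\partial\theta$ on a $W$-cube.

The cube is $x+\sum_l y_l\prod_{i\in S_l}\omega_i$, where the sets $S_l$ are disjoint and have the respective weights as sizes.

For $a,b\in\Omega$, let $q[a,b]$ be the cube whose $l$th argument is $a_l$ if $\omega_l=0$ and $b_l$ otherwise. Write $\mathbf 2=(2,\dots,2)$, and so on. Every $\rho=\partial\theta$ satisfies the *tricube identity*
$$\rho(q[\mathbf0,\mathbf1])=\sum_{\omega\in\{0,1\}^n}(-1)^{|\omega|}\rho(q[\omega,\mathbf2]).\tag{2}$$

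Let $J\subset\Omega$ be empty or a union of subproducts containing the base point. A *random extension* of $q|_J$ keeps the coefficients indexed by $J$ and chooses the others independently and uniformly in the unit box. Its expectation is written $\mathbf E(\,\cdot\mid q|_J)$, or $\mathbf E(\,\cdot\mid x)$ when only the root is fixed. For $J=\emptyset$ we speak of a *random grid*.

**Lemma 3.** Modulo equivalence, the law of a random extension depends only on the class of $q|_J$, and not on the base point. Its restriction to a subproduct $\Omega'$ is:

(a) a random extension of $q|_{J\cap\Omega'}$, if $J$ is a subproduct meeting $\Omega'$;

(b) a random grid, if $J$ is empty or is a single point outside $\Omega'$.

*Proof.* The extensions form a presentation, obtained by freezing coefficients. The law is its translation-invariant mean, so it does not depend on the base point.

If $q\sim q'$ on $J$, the coefficients of $N(q,q')$ indexed by $J$ are integers. They define an integer grid $\nu$, and $\Phi(\cdot,\nu)$ identifies the two sets of extensions, preserving measure and classes.

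For (a), and for $J=\emptyset$, choose the base point in $\Omega'$. For $J=\{a\}$ in (b), it suffices that restriction be surjective, since it then preserves asymptotic invariance. Extend a grid from $\Omega'$ by coordinatewise retractions. Then correct its value at $a$ by a multiple of $1[v_l=a_l]$, where $a_l\notin\Omega'_l$. ∎

### Functions and polynomials

**Lemma 4.** The following hold with controlled numbers of functions, norms and frequencies.

(a) A function on $X$ of norm $\le M$ is uniformly within $1/M$ of a smooth function on $X$ with no larger supremum.

(b) For $r=O(1)$, a function on $C^r(X)$ of norm $\le M$ is uniformly within $1/M$ of a sum of products $\prod_v u_v(p_v)$, where each $u_v$ has a frequency.

(c) For each frequency $\chi$ of size $\le M$, there are functions $u_a$ of frequency $\chi$ with $\sum|u_a|^2=1$.

*Proof.* Fix a smooth $\kappa$ supported in $(-1,1)$ with $\sum_{l\in\mathbb Z}\kappa(t-l)^2=1$. For an integer $\ell\ge2$ and $a\in\{0,\dots,\ell-1\}^d$, put
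$$b_a(x)=\prod_i\kappa(\ell x_i-a_i),\qquad \psi_a(x)=\sum_\nu b_a(\Phi(x,\nu))^2.$$
The support of $b_a$ meets each class at most once. Summing in decreasing weight gives $\sum_a\psi_a=1$. With $\ell$ large, this partition of unity proves (a).

For (b), let $p,p'$ be cubes in the unit box at which $\prod_v\psi_{a_v}(p_v)$ is nonzero. The values of $N(p,p')$, and hence its coefficients, are within $B/\ell$ of integers, with $B$ controlled and independent of $\ell$. So $p'$ is similarly close to a cube equivalent to $p$. The given function therefore varies little on the support of each product, and is close to a combination of these products. Now replace each $\psi_a$ by a Fejér mean over $A$.

For (c), form the $b_a$ on $X_<$, and take
$$u_a(x)=\sum_{\nu:\,\nu_{\rm top}=0}b_a(\Phi(x,\nu)_<)\,e(\chi\cdot\Phi(x,\nu)_{\rm top}).\qquad∎$$

**Lemma 5.** Let $j\le k$, and let $\theta:F\to\mathbb T$ be Borel with $\partial\theta=0$ on $(j+1)$-cubes. Then $\theta$ is, modulo 1, a real polynomial of weighted degree at most $j$.

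Suppose also that $\|\theta(x)-\theta(x')\|\le1/4$ whenever $x,x'$ lie in one component of $F\cap[-k-1,k+1]^d$ and $|x-x'|\le1/M$. Then the coefficients can be taken controlled.

*Proof.* Averaging over directions in a box expresses $e(\theta(x))$ as an average of products of translates of $e(\pm\theta)$. Continuity of translation in $L^1_{\rm loc}$ shows that $\theta$ is continuous.

A continuous real function on $\mathbb R^s$ with vanishing $(j+1)$-fold differences is a polynomial. Together with Newton's formula in the discrete variables, this writes $\theta$ as a real combination of the *basic monomials*
$$\prod_{i\text{ discrete}}\binom{m_ix_i}{\alpha_i}\prod_{i\text{ continuous}}x_i^{\alpha_i}.$$
The purely discrete coefficients are unique modulo 1, and the others are unique. Applying $(*)$ to a nonzero term of greatest weighted degree proves the degree bound.

Let $x^\circ$ be $x$ with its continuous coordinates set to zero. Under the extra hypothesis, following the segment from $x^\circ$ to $x$ bounds the real polynomial $\theta(x)-\theta(x^\circ)$ by $O(M)$ on the stated box. Interpolation bounds its coefficients. Reduce the remaining coefficients modulo 1. ∎

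**Lemma 6.** Let $1\le n\le k+2$, and let $\varepsilon$ be sufficiently small in terms of $k$ alone.

(a) A Borel function $\theta:X\to\mathbb T$ with $\partial\theta=0$ on $n$-cubes and $\mathbf E\|\theta\|\le\varepsilon$ is constant.

(b) If a Borel function $\rho:C^n(X)\to\mathbb T$ satisfies (2) and $\mathbf E\|\rho\|\le\varepsilon$, then $\rho=\partial\zeta$ for a Borel $\zeta:X\to\mathbb T$ with $\mathbf E\|\zeta\|=O(\varepsilon)$.

*Proof.* (a) The non-root vertices of a random cube rooted at $x$ are random points. So $\|\theta(x)\|\le2^n\varepsilon$ for every $x$. The small real lift of $\theta$ still has $\partial\theta=0$, and averaging over rooted cubes gives $\theta(x)=\mathbf E\theta$.

(b) In a random grid rooted at any $x$, the cubes $q[\mathbf0,\mathbf1]$ and $q[\mathbf0,\mathbf2]$ are independent. By (2) and Lemma 3(b), their $\rho$-values differ by $O(\varepsilon)$ in mean. So they are within $O(\varepsilon)$ in mean of $\zeta_0(x)=\arg\mathbf E(e(\rho)\mid x)$. In particular $\mathbf E\|\zeta_0\|=O(\varepsilon)$.

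By (2) and Lemma 3(a), $\rho-\partial\zeta_0$ is uniformly $O(\varepsilon)$. Its small real lift $\rho_1$ satisfies (2). Averaging (2) gives $\rho_1=\partial\zeta_1$, where $\zeta_1(x)=\mathbf E(\rho_1\mid x)$. Take $\zeta=\zeta_0+\zeta_1$. ∎

Lemma 6 also applies to $Z$, which is the set of classes of a step-1 presentation.

### Structures on $Z$

Fix a free abelian group $V$ of finite rank mapping onto $Z$. A *structure* $(X,g)$ consists of a presentation and a map $g:V\to F$ such that each $g_i$ is a polynomial of degree at most $w_i$, and the class of $g(v)$ depends only on the image of $v$ in $Z$. Thus $g$ sends cubes of $Z$ to classes of cubes. No bound is imposed on the coefficients of $g$.

A *structured function* is a function $H\circ g$ with $H$ a function on $X$. Its complexity bounds the complexity of $X$ and the norm of $H$. Several structured functions can be put on a common structure by taking the product of their presentations.

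A *refinement* of $(X,g)$ is a structure $(X',g')$ with a weighted map $\pi:F'\to F$ that sends classes into classes and satisfies $\pi g'=g$. Its complexity includes the coefficients of $\pi$. We pull functions back along $\pi$ without changing notation.

**Lemma 7.** Let $(X,g)$ have step $\le j$. The following refinements exist, with step $\le j$ and controlled complexity.

(a) Given $M$ elements $t\in Z$, there is a refinement with the same top group on which each $H(g(\cdot+t))$ is a structured function, for every function $H$ on $X$. Frequencies are preserved.

(b) Any refinement of $(X_<,g_<)$ of step $\le j-1$ extends to a refinement of $(X,g)$ with the same top coordinates.

(c) Let $\Lambda=\bigoplus_l\langle\chi_l\rangle\le\widehat A$. Suppose that $\theta_l(x)=\chi_l\cdot x_{\rm top}-S_l(x_<)\bmod1$ are functions on $X$, where $S_l$ is a polynomial of weighted degree $\le j$ with coefficients at most $M$. Suppose $\theta_l\circ g=0$, and $q_l\theta_l=0$ whenever $\chi_l$ has finite order $q_l$. Then there is a refinement with top group $\Lambda^\perp$ for which $\pi$ is $\Lambda^\perp$-equivariant.

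*Proof.* In each weight we may allow any group $\{z:\chi\cdot z\in\mathbb Z\text{ for all }\chi\text{ in a controlled list of integer vectors}\}$. Smith normal form turns it into a product of the required kind and preserves the form (1).

(a) For each $t$, lifted to $V$, adjoin variables $y_i\in F_i$ of weight $w_i-1$. When $w_i=1$, freeze $y_i$ at the fractional part of the constant $g_i(v+t)-g_i(v)$. Declare $(x,y)\sim(x',y')$ if $x\sim x'$ and $x+y\sim x'+y'$. The classes are parametrized by
$$\big(\Phi(x,\nu),\ \Phi(x+y,\nu+\nu')-\Phi(x,\nu)\big),\qquad \nu'_i=0\text{ if }w_i=1.$$
This map is weighted. It has the form (1), except that its $y_i$-coordinate may contain terms $\lambda_{il}\nu_l$ with $w_l=w_i-1$ and constant $\lambda_{il}\in F_i$. The substitution $y_i\mapsto y_i-\sum_l\lambda_{il}x_l$ removes these terms and gives groups of the kind just allowed.

Before this substitution, the new component of $g$ is $\Phi(g(v+t),\nu_0)-g(v)$, where the constant integer vector $\nu_0$ produces the frozen values. Its $i$th coordinate has degree at most $w_i-1$. The shifted function is $H(x+y)$.

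(b) Let $\Phi',\pi$ describe the lower refinement. For the top coordinates use $\Psi_{\rm top}\big(\pi x,N(\pi x,\pi\Phi'(x,\nu))\big)$. Two points are then equivalent exactly when both their lower parts and their images in $F$ are equivalent.

(c) We find a polynomial $\sigma:F_<\to F_{\rm top}$ of weighted degree $\le j$ with $\chi_l\cdot\sigma=S_l\bmod1$, one basic monomial at a time. For a purely discrete monomial, the coefficients of the $S_l$ define an element of $\widehat\Lambda=A/\Lambda^\perp$, which we lift to the unit box. For any other monomial, the coefficient vanishes when $\chi_l$ has finite order. The remaining $\chi_l$ are independent integer linear forms on the identity component of $F_{\rm top}$, so Cramer's rule gives a controlled solution.

The set where all $\theta_l$ vanish is a union of classes containing the image of $g$. In the coordinates $(x_<,\,x_{\rm top}-\sigma(x_<))$ it is the required presentation. ∎

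## 3. The spectral step

We prove the following statement by induction.

**I(k).** If $f$ is 1-bounded and $\|f\|_{U^{k+1}}\ge1/M$, then $|\langle f,s\rangle|\ge1/M'$ for a 1-bounded structured function $s$ of step $\le k$ and complexity $\le M'$, where $M'$ has height $a_k$.

Statement I(0) is trivial.

A *dual function of order $k$* is a function $\mathbb E_{h\in Z^k}\prod_{\omega\ne0}f_\omega(x+\omega\cdot h)$ with all $f_\omega$ 1-bounded. Let $\|\cdot\|_{\mathcal D_k}$ be the norm, possibly infinite, whose unit ball is their convex hull. It is invariant under shifts and conjugation, and $|\langle f,b\rangle|\le\|f\|_{U^k}\|b\|_{\mathcal D_k}$. It is also submultiplicative, by the argument of [GT2]: in a product of averages over $h$ and $h'$, substitute $h'=h+u$ and fix $u$.

**Lemma 8.** Assume I(k−1). A function $b$ with $\|b\|_{\mathcal D_k}\le M$ is within $1/M$ in $L^1$ of a structured function of step $\le k-1$ whose complexity has height $a_{k-1}+O(1)$.

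*Proof.* This is the Hahn–Banach argument of [G]. Normalize $\|b\|_{\mathcal D_k}\le1$. Apply I(k−1) with threshold $\varepsilon$, and let $\mathcal S$ be the resulting class of 1-bounded structured functions. By homogeneity, every $f$ satisfies
$$|\langle f,b\rangle|\le\varepsilon\|f\|_\infty+M'\sup_{s\in\mathcal S}|\langle f,s\rangle|.$$
By duality, $b$ is within $2\varepsilon$ in $L^1$ of $M'$ times a convex combination from $\mathcal S$. Randomly sampling $\lceil(M'/\varepsilon)^2\rceil$ terms costs at most a further $\varepsilon$. ∎

Radial retraction onto a disc is 1-Lipschitz and preserves frequencies. So approximants may always be given the same supremum bound as the function they approximate.

**Proposition 9.** Let $k\ge1$, and let $f$ be 1-bounded with $\|f\|_{U^{k+1}}^{2^{k+1}}\ge2\tau$. There is a function $\xi$ with
$$\|\xi\|_2=1,\qquad\|\xi\|_\infty\le\tau^{-2},\qquad|\langle f,\xi\rangle|\ge\tau^2,\qquad\|\xi\|_{U^{k+1}}\ge\tau^2.$$
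Moreover, for all $t\in Z$ and $\eta>0$, the function $\xi\,\overline{\xi(\cdot+t)}$ is uniformly within $\eta$ of a function whose $\mathcal D_k$ norm is controlled in terms of $1/\tau$ and $1/\eta$.

*Proof.* For an operator $Kv(x)=\mathbb E_tK_t(x)v(x+t)$, put $\|K\|_*=\max_t\|K_t\|_{\mathcal D_k}$. This norm is submultiplicative and invariant under adjoints. It dominates the supremum of the kernel, and hence the Hilbert–Schmidt (HS) norm. Define
$$B(u,v)(x)=\mathbb E_{h\in Z^{k+1}}\,v(x+h_1)u(x+h_2)\prod_{\omega\ne0,e_1,e_2}\mathcal C^{|\omega|+1}f(x+\omega\cdot h).$$
For 1-bounded $u,v$, the operators $S_u=B(u,\cdot)$ and $R_v=B(\cdot,v)$ have $*$-norm at most 1.

Put $Q=S_fS_f^*$. Since $\langle S_ff,f\rangle\ge2\tau$, we have $\langle Qf,f\rangle\ge4\tau^2$. Since $\operatorname{tr}Q\le1$, the spectrum of $Q$ has a gap of length at least $\tau^4/2$ in $[\tau^2,2\tau^2]$. The spectral projection $\Pi$ above this gap satisfies
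$$\operatorname{rank}\Pi\le\tau^{-2},\qquad\|\Pi f\|_2^2\ge\tau^4\operatorname{rank}\Pi.\tag{3}$$

*Reducing the rank.* We repeatedly shrink $\Pi$ while preserving (3). Suppose its range contains orthonormal vectors $\xi_0,\xi_1$. The functions $v=S_f^*\xi_0$ and $u=R_v^*\xi_1$ are 1-bounded. Also
$$\langle R_vf,\xi_0\rangle=\langle S_fv,\xi_0\rangle=\|v\|_2^2\ge\tau^2,\tag{4}$$
so $\|R_v^*\xi_0\|_2^2\ge\tau^4$.

If $\|u\|_2^2\le\tau^4/2$, the diagonal entries of $R_vR_v^*$ at $\xi_0$ and $\xi_1$ differ by at least $\tau^4/2$. Otherwise
$$\langle S_uS_f^*\xi_0,\xi_1\rangle=\langle R_vu,\xi_1\rangle=\|u\|_2^2>\tau^4/2.$$
Taking a real or imaginary part, we obtain in either case a self-adjoint $K$ with $\|K\|_*\le1$ whose compression to the range of $\Pi$ has spectral diameter at least $\tau^4/4$. This compression has a gap of length at least $\tau^6/4$. Split $\Pi$ at that gap, and keep a part that satisfies (3).

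After at most $\tau^{-2}$ steps, $\Pi$ is the projection onto a unit vector $\xi$. Then (3) gives the correlation. The bound $\|Q\|_{L^2\to L^\infty}\le1$ gives the supremum bound. Equation (4) with $\xi_0=\xi$, and Gowers–Cauchy–Schwarz, give the Gowers norm bound.

*Approximating $\Pi$.* The first projection is $\psi(Q)$, and each later one is $\psi(\Pi K\Pi+2\Pi)$, for some smooth real $\psi$ with $\psi(0)=0$ and first two derivatives at most $\tau^{-O(1)}$. Bernstein approximation gives a real polynomial $p$ with $p(0)=0$ and $|p'-\psi'|\le\eta_0$ on $[-8,8]$. Its degree and the logarithms of its coefficients are at most $(\tau\eta_0)^{-O(1)}$. Replace every $\psi$ by such a $p$.

For self-adjoint operators, $\|\psi(A)-\psi(A')\|_{\rm HS}\le\operatorname{Lip}(\psi)\|A-A'\|_{\rm HS}$. So an HS error $\epsilon\le1$ becomes at most $\tau^{-O(1)}(\epsilon+\eta_0)$ in one step. Take $\eta_0=\eta\,\tau^{C\tau^{-2}}$ with $C$ large. The composite polynomial then has at most exponential degree and doubly exponential coefficients. It approximates the final $\Pi$ in HS norm by an operator of controlled $*$-norm.

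Finally, $\Pi=Q(Q'\Pi Q')Q$, where $Q'=\psi(Q)$ with $\psi(0)=0$ and $\psi(t)=1/t$ for $t\ge\tau^2$. Approximate the middle factor in the same way. Multiplying on both sides by $Q$ turns an HS error into a uniform error for the kernel. The kernel of $\Pi$ is $\xi(x)\overline{\xi(x+t)}$. ∎

## 4. Models that pass prescribed tests

A *test* is a pair $(T,J)$, where $T$ is a function on $C^r(X)$ with $r\le2^{k+1}$, and $J$ is either empty or a face $\{0,1\}^s\times\{0\}^{r-s}$.

**W(j).** Given a structure $(X,g)$ of step $\le j$ and at most $M$ tests, there is a refinement $(X',g')$ of step $\le j$, with complexity of height $c_j$, such that each test satisfies
$$\mathbb E_t\Big|\,\mathbb E\big(T(gt)\bigm|t|_J\big)-\mathbf E_{X'}\big(T\bigm|g't|_J\big)\Big|\le1/M.\tag{5}$$
Here $t$ is a uniformly random $r$-cube in $Z$.

Statement W(0) is trivial. Note that the first term in (5) is unchanged by refinement.

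**Proposition 10.** For $1\le j\le k$, I(j−1) and W(j−1) imply W(j), with $c_j\le a_{j-1}+2c_{j-1}+O(1)$.

*Proof.* **Step 1: the biased frequencies.** By Lemma 4(b), after a controlled increase of $M$, we may assume that each test is a product $\prod_vu_v(p_v)$ with $u_v$ 1-bounded of frequency $\chi_v$.

Identify vertices with subsets of $[r]$. Call $S$ *free* if $|S|\le j$ and $S\notin J$. Put
$$\chi_S=\sum_{v\supset S}\chi_v,\qquad U_{S,h}(x)=\prod_{v\supset S}u_v(g(x+v\cdot h)).$$
We claim that for every free $S$,
$$\mathbb E\big|\mathbb E(T(gt)\mid t|_J)\big|^2\le\max_h\|U_{S,h}\|_{U^j}.\tag{6}$$

If $J\neq\emptyset$, expand the square by duplicating the directions outside $J$. No vertex of the second copy contains $S$. Fix all directions outside $S$. What remains is a Gowers inner product of order $|S|$ of 1-bounded functions, one of which is some $U_{S,h}$. Gowers–Cauchy–Schwarz and monotonicity give (6). If $J=\emptyset$, argue in the same way without duplication, averaging over $x$ alone when $S=\emptyset$.

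Call $\chi_S$ *biased* if the right side of (6) exceeds $M^{-2}$. Let $\Lambda$ be the group generated by the biased frequencies of all the tests. Write $\Lambda=\bigoplus_l\langle\chi_l\rangle$, where each $\chi_l$ is a controlled integer combination of biased frequencies and the finite orders $q_l$ are controlled. Choose $\eta>0$, with controlled reciprocal, so that $\sqrt\eta$ and all $q_l\sqrt\eta$ are sufficiently small in terms of $k$.

**Step 2: approximate relations.** For each biased $\chi_S$, I(j−1) gives a 1-bounded structured function $s$ of step $\le j-1$ such that $\beta=\mathbb E\,U_{S,h}\bar s$ has $1/|\beta|$ of height $a_{j-1}+O(1)$. For suitable $t_1,\dots,t_m$, the function
$$\frac1{m\beta}\sum_{i=1}^m(U_{S,h}\bar s)(x+t_i)$$
is within $|\beta|^{-1}m^{-1/2}$ of 1 in $L^2$. After taking products and applying Lemma 7(a), it is a structured function of frequency $\chi_S$.

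Do this for all biased frequencies at once. Retract to the unit disc, and multiply the resulting functions and their conjugates. We obtain a refinement with top group $A$, and 1-bounded functions $H_l$ of frequency $\chi_l$, such that $\|H_l\circ g-1\|_1\le\eta$.

**Step 3: exact relations.** The function $\Delta H_l$ on $(j+1)$-cubes does not depend on the top coordinates. Neither does $H_l^{q_l}$ when $q_l$ is finite. Apply W(j−1) with accuracy $\eta$ to the tests $(\Delta H_l,\emptyset)$, $(\Delta H_l,\{0\})$ and $(H_l^{q_l},\emptyset)$, and then apply Lemma 7(b).

On this refinement, $\mathbf E\Delta H_l=1+O(\eta)$. Hence $\mathbf E(1-|H_l|)=O(\eta)$ and $\mathbf E\|\partial\arg H_l\|=O(\sqrt\eta)$. By Lemma 6(b), there is a function $\theta_l$ on the refinement with $\partial\theta_l=0$ on $(j+1)$-cubes and
$$\mathbf E|H_l-e(\theta_l)|=O(\sqrt\eta).$$

By Lemma 6(a), for each $a\in A$ the function $\theta_l(x+a)-\theta_l(x)-\chi_l\cdot a$ is a small constant. These constants form a homomorphism $A\to\mathbb T$ with small image, so they vanish.

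By Lemma 3(b), for every $x$,
$$\mathbf E\Big(\prod_{\omega\ne0}\mathcal C^{|\omega|}H_l(c_\omega)\Bigm|x\Big)=e(-\theta_l(x))+O(\sqrt\eta).\tag{7}$$
The left side has Lipschitz constant controlled by the current complexity. So Lemma 5 puts $\theta_l$ in the form required by Lemma 7(c).

Multiply (7) by $H_l(x)$ and use the rooted test. This gives $\|e(\theta_l\circ g)-1\|_1=O(\sqrt\eta)$. By Lemma 6(a) on $Z$, the function $\theta_l\circ g$ is constant. When $q_l$ is finite, the third test gives $\mathbf E\|q_l\theta_l\|=O(q_l\sqrt\eta)$, so $q_l\theta_l$ is constant too. Subtract $\theta_l(g(0))$ from $\theta_l$. Lemma 7(c) now gives a refinement with top group $\Lambda^\perp$.

**Step 4: descending one degree.** Consider an original test. Suppose some free $S$ has $\chi_S\notin\Lambda$. By (6), the first term of (5) has $L^1$ norm at most $1/M$. The second term vanishes on averaging over the top coefficient indexed by $S$. This remains true after any further use of Lemma 7(b).

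Otherwise, $T$ is invariant under adding top cubes that vanish on $J$. If $J=\emptyset$, it is therefore a test on the lower presentation.

If $J\neq\emptyset$, let $\mathrm{pr}$ be the projection onto $J$, and put $\chi'_v=\sum_{\mathrm{pr}(v')=v}\chi_{v'}$ for $v\in J$. Lemma 4(c) gives functions $u_{v,a}$ of frequency $\chi'_v$ with $\sum_a|u_{v,a}|^2=1$. Then
$$T(p)=\sum_{(a_v)}\Big(\prod_{v\in J}u_{v,a_v}(p_v)\Big)T_a(p),\qquad T_a(p)=T(p)\prod_{v\in J}\overline{u_{v,a_v}(p_v)}.$$
The bracket depends only on $p|_J$. Each $T_a$ is invariant under every top cube $z$, because $z-z\circ\mathrm{pr}$ vanishes on $J$. So $T_a$ is a test on the lower presentation.

Apply W(j−1) once to all these lower tests, with accuracy $1/M$ divided by the number of terms, and use Lemma 7(b). This proves (5).

The construction composes one use of I(j−1), two uses of W(j−1), and a bounded number of controlled operations. ∎

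## 5. Integrating approximate cocycles

Write a cube as $[a,b]$, where $a,b$ are its opposite faces in a chosen direction. A function $\rho$ on the $n$-cubes of $F$ is *additive* if $\rho[a,b]+\rho[b,c]=\rho[a,c]$ in every direction. Then $\rho[a,a]=0$ and $\rho[b,a]=-\rho[a,b]$. A *cocycle* is an additive function that is invariant under permuting the directions.

A smooth function is *tame* if its first derivatives on each ball are controlled in terms of the data and the radius. The next lemma does not involve classes.

**Lemma 11.** Let $n\le k+1$. Every smooth cocycle $\rho$ on the $n$-cubes of $F$, with values in $\mathbb R$ or $\mathbb T$, equals $\partial\lambda$ for a smooth $\lambda$. If $\rho$ is tame, then $\lambda$ can be taken tame.

*Proof.* **Existence.** We induct on $n$ and then on $d$. The cases $n=0$ and $d=0$ are trivial. Choose a coordinate $i$ and put $w=\min(w_i,n)$. For $y\in F_ie_i$, define a cocycle on $(n-w)$-cubes by
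$$\rho^y(c)=\rho\big((\omega,\omega')\mapsto c_\omega+\omega'_1\cdots\omega'_w\,y\big).$$
If $J$ is the face on which $w$ given directions equal 1, then
$$\rho(c+y1_J)=\rho(c)+\rho^y(c|_J).\tag{8}$$
To see this, duplicate the symbol $1$ as $1'$ in these directions, and add $y$ where all $w$ arguments are $1'$. This gives a grid. Split each interval $(0,1')$ into $(0,1)$ and $(1,1')$. Every mixed term is constant in some direction and so vanishes. The two pure terms give (8).

In particular, $\rho^{y+y'}(c)=\rho^y(c)+\rho^{y'}(c+y)$. Also $(\partial\lambda)^y=(-1)^w\partial(\lambda(\cdot+y)-\lambda)$.

If $F_i$ is discrete, take $y=e_i/m_i$ and write $\rho^y=\partial\lambda'$ by induction. Solve $\lambda(x+y)-\lambda(x)=(-1)^w\lambda'(x)$ by summation. If $F_i=\mathbb R$, write $\frac d{dy}\rho^y|_{y=0}=\partial\lambda'$, and integrate $(-1)^w\lambda'$ in $x_i$ to get $\lambda$.

In both cases $(\rho-\partial\lambda)^y=0$ for all $y$. By (8) and its reflections, $\rho-\partial\lambda$ does not depend on coordinate $i$. Induction on $d$ proves existence.

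**Bounds.** Let $b$ be the continuous real lift of $\lambda(x)-\lambda(x^\circ)$ that vanishes at the points $x^\circ$. Then $\partial b(c)$ lifts $\rho(c)-\rho(c^\circ)$. So $\partial b$ is tame, and is controlled on controlled balls.

Let $I_i$ be interpolation in $x_i$ at the nodes $0,1/m_i,\dots,(n-1)/m_i$. Whitney's theorem, or summation in the discrete case, controls $(1-I_i)b$. Hence
$$b-I_1\cdots I_db=\sum_iI_1\cdots I_{i-1}(1-I_i)b$$
is controlled on controlled balls. By $(*)$, the Newton coefficients of $I_1\cdots I_db$ of weighted degree at least $n$ are controlled. Let $P$ be the sum of the other terms. Then $\partial P=0$, and $b_1=b-P$ is controlled on controlled balls.

For a continuous coordinate $i$,
$$b_1(x)=\int_0^1\partial b\big((x+|\omega|te_i)_\omega\big)\,dt-\sum_{l=1}^n(-1)^l\binom nl\int_0^1b_1(x+lte_i)\,dt.$$
Every term has controlled $x_i$-derivative. So $\lambda-P$ is tame. ∎

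From now on $n=k+1$. Given a function $G$ on $C^n(X)$, define on grids on $\{0,1,2\}^n$
$$Y(q)=\prod_\omega\mathcal C^{|\omega|}G(q[\omega,\mathbf2]),\qquad T(q)=Y(q)\,\overline{G(q[\mathbf0,\mathbf1])}.$$

**Proposition 12.** Let $(X,g)$ have step $\le k-1$, and let $\varphi:Z\to\mathbb T$. Let $G$ be a smooth 1-bounded function on $C^n(X)$, invariant under permuting the directions. Suppose that $\varepsilon$ is sufficiently small in terms of $k$ alone, and that

(i) $|\mathbf ET-1|\le\varepsilon$;

(ii) $\mathbb E_{x\in Z}|\mathbf E(T\mid g(x))-1|\le\varepsilon$;

(iii) $\mathbb E_c|\mathbf E(Y\mid gc)-e(\partial\varphi(c))|\le\varepsilon$, where $c$ is a random $n$-cube of $Z$.

Then $e(\varphi)$ is within $O(\varepsilon^{1/8})$ in $L^1$ of a 1-bounded structured function of step $\le k$. Its complexity is controlled in terms of the complexity of $X$ and the norm of $G$.

*Proof.* Write $\approx$ for an error $O(\varepsilon^{1/4})$ in mean. By (i), on a random grid, $|G|=1$ and $G(q[\mathbf0,\mathbf1])=Y(q)$ up to mean error $O(\sqrt\varepsilon)$.

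**Step 1: a distinguished line at every point.** Fix any $x\in F$, and take a random grid on $\{0,\dots,4\}^n$ rooted at $x$. For distinct $a,b\in\{1,2,3\}$, put
$$Y_{ab}=\prod_{\omega\ne0}\mathcal C^{|\omega|}G(q[a\omega,\mathbf b]),\qquad\phi(v)=\arg G(q[v,\mathbf4]).$$
For $\omega\ne0$, the subproduct $\prod_l\{a\omega_l,b,4\}$ misses the root. By Lemma 3(b), $G(q[a\omega,\mathbf b])=e(\partial\phi[a\omega,\mathbf b])$ up to mean error $O(\sqrt\varepsilon)$. By (2), with the same error,
$$Y_{ab}=e\big(\partial\phi[\mathbf0,\mathbf a]-\partial\phi[\mathbf0,\mathbf b]\big).$$
Therefore $Y_{12}Y_{23}Y_{31}$ has mean $1+O(\sqrt\varepsilon)$.

For cubes $c,c'$ with a common root, define
$$K(c,c')=\mathbf E\big(Y_{12}\bigm|q[\mathbf0,\mathbf1]=c,\ q[\mathbf0,\mathbf2]=c'\big).$$
This function is 1-bounded, tame and constant on classes. It defines an integral operator $K_x$ on $L^2$ of the classes of cubes rooted at $x$. Translating by $-x$ identifies all these spaces with $L^2$ of one unit box.

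Given the three cubes $q[\mathbf0,\mathbf a]$, the variables $Y_{12},Y_{23},Y_{31}$ depend on disjoint sets of coefficients. So $\operatorname{tr}K_x^3=1+O(\sqrt\varepsilon)$. Since $\|K_x\|_{\rm HS}\le1$, the top singular value $\sigma_x$ is $1-O(\sqrt\varepsilon)$. Thus the top eigenvalue of $K_xK_x^*$ is simple, with gap at least $1/2$, and its eigenprojection $\Pi_x$ is tame in $x$.

Choose unit eigenvectors $s_x$ by parallel transport, $\dot s=\dot\Pi s$, along the rays from $x^\circ$. They are tame. Indeed, $(1-\Pi)ds=(d\Pi)s$. The remaining component $\langle ds,s\rangle$ is a 1-form that vanishes radially and has exterior derivative bounded by $2\|d\Pi\|^2$. The integral formula in the Poincaré lemma therefore controls it.

Put $s'_x=\sigma_x^{-1}K_x^*s_x$. The formula $s_x=\sigma_x^{-1}K_xs'_x$ defines $s_x(c)$ for every cube rooted at $x$. It also shows that $\widetilde G(c)=s_{c_0}(c)$ is tame. Both $s_x$ and $s'_x$ are unit vectors bounded by $1/\sigma_x$, so their moduli are $\approx1$. Expanding the squared $L^2$ distance gives, for every $x$,
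$$Y_{12}\approx s_x(q[\mathbf0,\mathbf1])\,\overline{s'_x(q[\mathbf0,\mathbf2])}.\tag{9}$$

Since the eigenvalue is simple, for $x\sim x'$ there is $\alpha(x,x')\in\mathbb T$ with
$$s_{x'}=e(\alpha(x,x'))\,s_x$$
as functions of classes. We have $\alpha(x,x')+\alpha(x',x'')=\alpha(x,x'')$. The function $\alpha(x,\Phi(x,\nu))$ is tame, because its exponential is the mean of $\widetilde G(\Phi(c,\nu))\overline{\widetilde G(c)}$ over cubes rooted at $x$.

Put $\gamma(x)=\mathbf E(G\,\overline{\widetilde G}\mid x)$. This function is tame and 1-bounded, and $\gamma(x')=e(-\alpha(x,x'))\gamma(x)$ for $x\sim x'$. Since $\mathbf E(T\mid x)=\langle K_xG,G\rangle$, equation (9) gives
$$1-|\gamma(x)|\le|\mathbf E(T\mid x)-1|+O(\varepsilon^{1/4}).\tag{10}$$

**Step 2: an exactly additive function.** Fix any cube $c$, and extend it randomly to $\{0,1,2,3\}^n$. Apply (9) in each subgrid $\prod_l\{\omega_l,2,3\}$, rooted at $c_\omega$. Apply $\mathcal C^{|\omega|}$ and multiply over $\omega$. Each factor $G(q[v,\mathbf3])$ that appears has modulus $\approx1$, and appears equally often conjugated and unconjugated. Hence
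$$\widetilde Y:=\prod_\omega\mathcal C^{|\omega|}\widetilde G(q[\omega,\mathbf2])\approx\prod_\omega\mathcal C^{|\omega|}s'_{c_\omega}(q[\omega,\mathbf3]).$$
Given $c$, the two sides are independent. So $\widetilde Y\approx e(R(c))$ for every $c$, where $R(c)=\arg\mathbf E(\widetilde Y\mid c)$. The function $R$ is tame, and
$$R(c')=R(c)+\sum_\omega(-1)^{|\omega|}\alpha(c_\omega,c'_\omega)\qquad(c\sim c').\tag{11}$$

Now fix any grid $q$ on $\{0,1,2\}^n$, and extend it randomly by a new symbol $*$ in each direction. On each cube occurring in (2), Lemma 3(a) gives $R\approx\partial\phi$, where now $\phi(v)=\arg\widetilde G(q[v,*])$. Consequently
$$D(q)=\sum_\omega(-1)^{|\omega|}R(q[\omega,\mathbf2])-R(q[\mathbf0,\mathbf1])$$
is uniformly $O(\varepsilon^{1/4})$. Regard $D(q)$ as a small real number. It is constant on classes by (11). Put
$$\rho(c)=R(c)+\mathbf E(D\mid c).$$
Then $\rho$ is tame, is uniformly within $O(\varepsilon^{1/4})$ of $R$, and satisfies (11).

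To prove that $\rho$ is additive, place $c_1=[a,b]$, $c_2=[b,b']$ and $c_3=[a,b']$ in one grid, and extend it randomly by $*$. Let $D_1,D_2,D_3$ be the resulting values of $D$. Then $R(c_i)+D_i$ is the alternating sum over $c_i$ of the single function $v\mapsto R(q[v,*])$. So
$$D_1+D_2-D_3\equiv R(c_3)-R(c_1)-R(c_2)\pmod 1.$$
The left side is uniformly small, so it is a constant real number. Taking means proves additivity.

**Step 3: symmetry.** A transposition $\pi$ of directions commutes with $K_x$. So it multiplies $s_x$ by a sign $e(a(x))$, where $a:X\to\{0,\frac12\}$ is continuous. The definitions give $\rho(c\circ\pi)=\rho(c)+\partial a(c)$.

On an $(n+1)$-cube, consider the difference of the values of $\rho$ on the two opposite faces in the last direction. Additivity around a square shows that this quantity is unchanged when the last direction is exchanged with any other. So it is invariant under all permutations. It follows that $\partial a=0$ on $(n+1)$-cubes.

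Since $G$ is symmetric, $a(x)=0$ whenever $\gamma(x)\ne0$. By (i) and (10), $\mathbf E\|a\|=O(\varepsilon^{1/4})$. Lemma 6(a) gives $a=0$. Thus $\rho$ is a cocycle.

**Step 4: the new presentation.** By Lemma 11, $\rho=\partial\lambda$ with $\lambda$ tame. By (11), the tame function
$$\Theta(x,\nu)=\lambda(\Phi(x,\nu))-\lambda(x)-\alpha(x,\Phi(x,\nu))$$
has $\partial\Theta=0$ on the $n$-cubes of $F\times\mathbb Z^d$. By Lemma 5, it lifts to a polynomial of weighted degree $\le k$ with controlled coefficients. We may take $\Theta(x,0)=0$.

Adjoin a real coordinate $z$ of weight $k$, with $\Phi_{d+1}=z+\nu_{d+1}-\Theta(x,\nu)$. This defines a presentation $X^+$, because its classes are those of the equivalence relation
$$x\sim x',\qquad z'+\lambda(x')\equiv z+\lambda(x)+\alpha(x,x')\pmod1.$$
Moreover, $H(x,z)=e(z+\lambda(x))\gamma(x)$ is a 1-bounded function on $X^+$ of controlled norm.

**Step 5: lifting $g$.** Write $\gamma=|\gamma|e(\mu)$. Choose $\mu$ so that $\mu(x')=\mu(x)-\alpha(x,x')$ also holds on the classes where $\gamma$ vanishes. Since
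$$\mathbf E\big(|G-\gamma(x)\widetilde G|^2\bigm|x\big)\le1-|\gamma(x)|^2,$$
every cube $c$ of $F$ satisfies
$$\mathbf E(Y\mid c)=e\big(\partial(\lambda+\mu)(c)\big)+O\Big(\varepsilon^{1/4}+\sum_\omega(1-|\gamma(c_\omega)|)^{1/2}\Big).$$

By (11), the function $\partial\big(\varphi-(\lambda+\mu)\circ g\big)$ on cubes of $V$ descends to cubes of $Z$. It satisfies (2). By (ii), (iii) and (10), its mean norm is $O(\varepsilon^{1/8})$. By Lemma 6(b), it equals $\partial\zeta$ for some $\zeta:Z\to\mathbb T$ with $\mathbb E\|\zeta\|=O(\varepsilon^{1/8})$.

Therefore $\varphi-\zeta-(\lambda+\mu)\circ g$ lifts to a real polynomial $P$ on $V$ of degree at most $k$. By the description of the classes of $X^+$, the map $g^+=(g,P)$ defines a structure. Finally,
$$H\circ g^+=e(\varphi-\zeta)\,|\gamma\circ g|,$$
which is within $O(\varepsilon^{1/8})$ of $e(\varphi)$ in $L^1$. ∎

## 6. Closing the induction

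**Proposition 13.** I(k−1) and W(k−1) imply I(k), with $a_k\le a_{k-1}+c_{k-1}+O(1)$.

*Proof.* Take $\tau=M^{-2^n}/2$, and let $\xi$ be given by Proposition 9. Let $\varepsilon$ be a sufficiently large power of $\tau$, and let $\eta$ be a sufficiently large power of $\varepsilon$. The exponents depend only on $k$.

*Passing to a phase.* We have $|\xi|\ge1/2$ on a set of density at least $3\tau^4/4$. Put $\xi'=\sum_{i\le m}z_i\,\xi(\cdot+t_i)$, with $t_i$ uniform in $Z$ and $z_i$ uniform in the unit disc. At each point,
$$\mathbb P(|\xi'|<\eta)\le(1-3\tau^4/4)^m+4\eta^2.$$
So for a controlled $m$, some choice has $|\xi'|\ge\eta$ outside a set of density $5\eta^2$.

Put $\varphi=\arg\xi'$ and $b_t=e(\varphi)\overline{\xi(\cdot+t)}$. Outside the exceptional set,
$$b_t=\xi'\,\overline{\xi(\cdot+t)}\,\max(|\xi'|^2,\eta^2)^{-1/2}.$$
By Proposition 9, polynomial approximation and submultiplicativity, the right side is uniformly within $\eta^2$ of a function of controlled $\mathcal D_k$ norm. By Lemma 8, each $b_t$ is within $O(\eta)$ in $L^1$ of a structured function of step $\le k-1$ that is bounded by $\tau^{-2}$ and has complexity of height $a_{k-1}+O(1)$.

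*Finding the approximate cocycle.* For every $n$-cube $c$ of $Z$,
$$e(\partial\varphi(c))=\|\xi\|_{U^n}^{-2^n}\ \mathbb E_{c'}\prod_\omega\mathcal C^{|\omega|}b_{c'_\omega}(c_\omega),$$
because $c+c'$ is a uniformly random cube. Sample a controlled number of cubes $c'$, and substitute the structured approximants. Then retract to the unit disc, smooth by Lemma 4(a), and average over permutations of the directions. This gives a structure $(X,g)$ of step $\le k-1$ and a smooth symmetric 1-bounded function $G$ on $C^n(X)$ with
$$\mathbb E_c|G(gc)-e(\partial\varphi(c))|=O(\varepsilon).$$

*Passing to a model.* Regard $Y$ and $T$ as functions of $2n$-cubes through the embedding
$$\{0,1,2\}^n\to\{0,1\}^{2n},\qquad a\mapsto\big((1[a_l=1])_l,\ (1[a_l=2])_l\big).$$
Comparing coefficients shows that random extensions of cubes restrict to random extensions of grids. In $Z$, each cube $q[\omega,\mathbf2]$ is uniformly distributed. So by (2), on $Z$ we have $Y=e(\partial\varphi(q[\mathbf0,\mathbf1]))$ and $T=1$ up to mean error $O(\varepsilon)$.

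Apply W(k−1) to the three tests $(T,\emptyset)$, $(T,\{0\})$ and $(Y,\{0,1\}^n\times\{0\}^n)$. The refinement satisfies (i)–(iii) of Proposition 12 with error $O(\varepsilon)$. Hence $e(\varphi)$ is within $O(\varepsilon^{1/8})$ of a 1-bounded structured function of step $\le k$.

Since $\xi=e(\varphi)\overline{b_0}$, it follows that $\xi$ is within $\tau^2/2$ in $L^1$ of a structured function of step $\le k$ bounded by $\tau^{-2}$. As $|\langle f,\xi\rangle|\ge\tau^2$, this proves I(k). ∎

Propositions 10 and 13 prove I(k) and W(k) for all $k$. They also give $a_k+c_k\le3(a_{k-1}+c_{k-1})+O(1)$, so $a_k+c_k=O(3^k)$.

## 7. Proof of Theorem 1

The dual function $b(x)=\mathbb E_{h\in Z^n}\prod_{\omega\neq0}\mathcal C^{|\omega|+1}f(x+\omega\cdot h)$ satisfies $\langle f,b\rangle\ge\delta^{2^n}$. Lemma 8, applied at order $k+1$, gives a 1-bounded structured function $H\circ g$ of step $\le k$ with $|\langle f,H\circ g\rangle|\ge\delta^{2^n}/2$ and complexity of height $O(3^k)$. It remains to realize it on $\mathcal N_{k,D}$ at controlled cost.

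Let $\mathcal P$ be the space of real polynomials in $d$ variables of weighted degree at most $k$. Use the basis $\prod_i\binom{\nu_i}{\alpha_i}$, ordered by increasing weighted degree. Its integer span consists of the polynomials that are integer-valued on $\mathbb Z^d$. Define operators on $\mathcal P$ by
$$A(x)P=P(\Phi(x,\cdot)),\qquad A(x)^{-1}P=P(N(x,\cdot)),\qquad u(x)=A(x)A(0)^{-1}.$$
Since $\Phi$ and $N$ are weighted,
$$u(x)=I+\sum_{\alpha\ne0}x^\alpha u_\alpha,$$
where $u_\alpha$ has controlled entries and lowers degree by at least the weighted degree of $x^\alpha$. Pad each degree to a common controlled dimension $D$, letting the operators fix the new basis vectors. Then $u(x)\in L$.

If $x\sim x'$, the operator $u(x')u(x)^{-1}$ sends $P$ to $P(N(x,\Phi(x',\cdot)))$. This preserves integer-valued polynomials, so the operator lies in $\Gamma$. Thus
$$\iota(x)=u(x)^{-1}\Gamma$$
is constant on classes.

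The $l$th block superdiagonal of $u(g(v))^{-1}$ has degree at most $l$ in $v$. Each multiplicative derivative lowers these degree bounds by one, so the $j$-fold derivatives take values in $L_j$. This is therefore a polynomial map $V\to L$. Hence $\iota\circ g:Z\to\mathcal N_{k,D}$ is polynomial.

Suppose that $x,x'$ lie in the unit box and that $\iota(x),\iota(x')$ are at distance $\eta\le1$. Then $u(x')\,y\,u(x)^{-1}\in\Gamma$ for some $y$ within $O(\eta)$ of the identity. So the entries of $A(x')A(x)^{-1}$ are within $B\eta$ of integers, with $B$ controlled.

One of these entries is $N_i(x,x')$, namely the constant coefficient of the image of $\nu_i$. Thus $x'=\Phi(x,N(x,x'))$ is within a controlled multiple of $\eta$ of a point equivalent to $x$. It follows that $H$ defines a function on $\iota(F)$ with controlled Lipschitz constant. Extend its real and imaginary parts to $\mathcal N_{k,D}$ by McShane's formula, and retract to the unit disc. ∎

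## 8. Proof of Theorem 2

Start with the Gowers inner product of order $n=k+1$ whose entries are all $f$. Suppose such an inner product has modulus at least $\beta$. Averaging out all vertices but one gives a dual function $b$ with $\|b\|_2^2\ge\beta^2$. By Lemma 8, we may replace the function at that vertex by a 1-bounded structured approximation to $\bar b$, keeping modulus at least $\beta^2/2$.

Do this at each nonzero vertex. We obtain 1-bounded functions $H_\omega$ on a common structure of step $\le k$ such that
$$\Big|\mathbb E_xf(x)\,\mathbb E_h\prod_{\omega\ne0}H_\omega(g(x+\omega\cdot h))\Big|\ge\beta_0=\delta^{O(1)}.\tag{12}$$

Index $r=2^n-1$ directions by the nonempty sets $S\subset[n]$. Define $v^\omega\in\{0,1\}^r$ by $v^\omega_S=\sum_{i\in S}\omega_i\bmod2$, and put
$$T(p)=\prod_{\omega\ne0}H_\omega(p(v^\omega)).$$
In characteristic 2, the values of a random rooted $r$-cube at the points $v^\omega$ form a random $n$-cube with the same root. So the rooted average of $T$ over $Z$ is the inner average in (12).

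By W(k), there is a refinement $(X',g')$ on which $H^*(x)=\mathbf E(T\mid x)$ satisfies $|\mathbb E\,f\cdot(H^*\circ g')|\ge\beta_0/2$.

For $1\le w\le k$, put $s=n-w+1$ and
$$Q_w(v)=\Big(2^{s-1}-\sum_{\emptyset\ne S\subset[s]}v_S\Big)\prod_{i=s+1}^n(1-v_{\{i\}}).$$
This integer polynomial has degree $w$. It equals $2^{n-w}$ at $v^0=0$, and it vanishes at every other $v^\omega$.

For $y\in F'_i$, adding $yQ_{w_i}$ to the $i$th coordinate of a cube leaves $T$ unchanged and moves the root by $2^{n-w_i}ye_i$. Since the mean is translation-invariant, $H^*$ is invariant under $2^{n-w_i}F'_i$ in coordinate $i$. So $H^*$ does not depend on the continuous coordinates, and it depends on a discrete coordinate only through $m_ix_i\bmod2^{n-w_i}$.

Take $V=\mathbb Z^m$, and lift $x\in\mathbb F_2^m$ to $|x|\in\{0,1\}^m$. Then $H^*(g'(x))$ is a function of the quantities
$$P_i(x)=m_i\,g'_i(|x|)/2^{n-w_i}\bmod1$$
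for the discrete coordinates $i$. The numerator is an integer combination of monomials $\prod_{l\in S}|x_l|$ with $|S|\le w_i$. Such a monomial divided by $2^a$ is a non-classical polynomial of degree at most $|S|+a-1$ [TZ]. Hence each $P_i$ has degree at most $k$.

Fourier expansion on $\prod_i\mathbb Z/2^{n-w_i}$ writes $H^*\circ g'$ as a combination of at most $2^{kd'}$ phases of degree at most $k$, with 1-bounded coefficients. Here $d'$ is the number of coordinates of $X'$, which has height $O(3^k)$. One of these phases has correlation at least $2^{-kd'}\beta_0/2$ with $f$. ∎
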